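# Retract rationality is not a p-local property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scavia proved that a torus which is $p$-retract rational for every prime $p$ is retract rational, and asked whether the same holds for all varieties and for classifying spaces of all linear algebraic groups. We answer both questions negatively. For varieties, we give an explicit example in characteristic zero that has unirational parametrizations of degrees $2^{14}$ and $3^{14}$ and is not retract rational even over $\mathbb C$. We also construct, from a family of tori, a complex variety that is retract rational but not stably rational.

## 1. Introduction

Varieties are geometrically integral. A variety $X$ is *retract rational* (Saltman [Sal]) if there are nonempty open sets $U\subset X$ and $\Omega\subset\mathbb A^N$ with morphisms
$$U\xrightarrow{\ \iota\ }\Omega\xrightarrow{\ \rho\ }U,\qquad \rho\iota=\mathrm{id}.\tag{1}$$
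It is *$p$-retract rational* (Merkurjev [Mer]) if such a lifting $\iota$ exists after replacing $U$ by a finite cover of degree prime to $p$. We only need that a dominant rational map $\mathbb A^{\dim X}\dashrightarrow X$ of degree prime to $p$ makes $X$ $p$-retract rational. For a linear algebraic group $\mathcal G$, we say that $B\mathcal G$ has one of these properties if $V/\mathcal G$ has it for a generically free representation $V$.

### Previous results

Scavia [Sca, Theorem 1.1 and Corollary 1.2] proved that $p$-retract rationality for all $p$ implies retract rationality for tori, and for $B\mathcal G$ with $\mathcal G$ of multiplicative type. For later work on tori see [NT]. Scavia asked whether the implication holds for all varieties, and whether it holds for all $B\mathcal G$. Unramified cohomology cannot detect a counterexample [Mer, Corollary 7.5].

The closest negative result I know is due to Yang, Yu and Zhu [YYZ]. They found smooth cubic threefolds, hence irrational varieties, with unirational parametrizations of coprime degrees. Smooth cubic threefolds remain irrational after multiplication by $\mathbb P^1$ [Cub], but some are stably rational [TZ]. Question 1.4 of [YYZ] asks whether a complex variety with parametrizations of coprime degrees can fail to be stably rational.

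Hotchkiss and Stapleton [HS, §1] record two related open problems over $\mathbb C$. One is to find a stably irrational, rationally connected variety with an integral decomposition of the diagonal. The other is to find a stably irrational, retract rational variety.

### New results

**Theorem A.** *Let $k$ be a field of characteristic $0$, or a field of characteristic at least $5$ that is not algebraic over its prime field. There is a smooth $k$-variety $X$ with the following properties.*

1. *There are dominant rational maps $\mathbb A^{\dim X}\dashrightarrow X$ whose degrees are a power of $2$ and a power of $3$. In particular, $X$ is $p$-retract rational for every prime $p$.*
2. *$X$ is not retract rational over any field extension of $k$.*

*If $k$ contains a primitive twelfth root of unity $\zeta_{12}$, one can take $\dim X=69$, with degrees $2^{14}$ and $3^{14}$.*

Over $\mathbb C$, a smooth projective model of $X$ answers [YYZ, Question 1.4]. Parametrizations of coprime degrees give an integral decomposition of the diagonal, so this model also solves the first problem from [HS].

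Throughout, put $\Gamma_0=\mathbb Z+\mathbb Z\sqrt2\subset\mathbb R$.

**Theorem B.** *Let $K$ be a field having a valuation with value group $\Gamma_0$ and residue characteristic different from $2$ and $3$, for example $\mathbb Q(x)$ or $\mathbb C(x,y)$. There is a finite étale solvable $K$-group scheme $\mathcal G$ such that $B\mathcal G$ is $p$-retract rational for every prime $p$, but is not retract rational.*

**Theorem C.** *There is a smooth projective complex variety that is retract rational but not stably rational. It is birational to a torus over $\mathbb C(x,y)$.*

Thus, over $\mathbb C$, both of the following implications are strict:
$$\text{stably rational}\ \Longrightarrow\ \text{retract rational}\ \Longrightarrow\ p\text{-retract rational for all }p.$$
I do not settle the question for $B\mathcal G$ when $\mathcal G$ is constant or the ground field is algebraically closed.

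### Method and credits

We construct torsors whose $2$-primary and $3$-primary parts prevent each other from moving along rational curves. The obstruction disappears if either prime is ignored. This use of two primes is inspired by Florence's homogeneous spaces with a zero-cycle of degree one and no rational point [Flo].

The passage to algebraically closed fields in §5 is inspired by the degeneration invariants of [NS] and [HS], but is proved directly. Theorem C uses the motivic volume of [NS]. The possibility of using it for this purpose was raised by Pavic and Schreieder [PS].

### Two elementary remarks

**(E1)** Over an infinite field, if $X\times X'$ is retract rational, then so is $X$. Indeed, rational points are dense in $X\times X'$. Restrict $\iota$ to a slice $X\times\{x'\}$ meeting $U$, and compose $\rho$ with the projection to $X$.

**(E2)** Let $k'/k$ be Galois of degree $m$, and let $X$ be a quasi-projective $k'$-variety. Over $k'$, the Weil restriction $R_{k'/k}X$ becomes the product of the conjugates of $X$. Hence a unirational parametrization of $X$ of degree $e$ gives one of $R_{k'/k}X$ of degree $e^m$. By (E1), if $X$ is not retract rational over an infinite field $F\supset k'$, then neither is $R_{k'/k}X$.

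## 2. The varieties $X_d$

In §§2–3, $k$ is a field of characteristic different from $2$ and $3$ that contains $\zeta_{12}$. We identify $\mathbb Z/6$ with $\mu_6$. For $p\in\{2,3\}$, put $p'=6/p$.

### The group action

Let $a_p=\operatorname{diag}(1,\zeta_p,\dots,\zeta_p^{p-1})$, and let $b_p$ be the permutation matrix $e_j\mapsto e_{j+1}$, $j\in\mathbb Z/p$. They have order $p$ and satisfy $a_pb_p=\zeta_pb_pa_p$. Their images generate a subgroup $A_p\cong(\mathbb Z/p)^2$ of $\mathrm{PGL}_p(k)$. With $i^2=-1$, put
$$c_2=\frac1{i-1}\begin{pmatrix}1&i\\1&-i\end{pmatrix},\qquad c_3:e_j\mapsto e_{-j}.$$
The matrix $c_p$ has order $p'$ and normalizes $A_p$. Conjugation by $c_2$ permutes the three nontrivial elements of $A_2$ cyclically, and conjugation by $c_3$ inverts $A_3$. Consequently:

$(*)$ *An abelian subgroup of $A_p\rtimes\langle c_p\rangle\subset \mathrm{PGL}_p(k)$ that is not contained in $A_p$ has order $p'$.*

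Let $I=\{(1,0),(0,1),(1,1)\}\times\{1,2\}$, with elements written $(\lambda,j)$. Define
$$Y^{(p)}=(\mathrm{PGL}_p)^I,\qquad Y=Y^{(2)}\times Y^{(3)},\qquad Q=W=(\mathbb Z/6)^2,$$
$$G=(A_2^I\times A_3^I)\rtimes W.$$
Here $w=(w_1,w_2)\in W$ acts on the factor indexed by $(p,\lambda,j)$ through conjugation by $c_p^{w_j}$. We have $\dim Y=66$ and $|G|=6^{14}$.

Let $(q,\alpha w)\in Q\times G$ act on the $(p,\lambda,j)$-factor of $Y$ by
$$y\longmapsto a_p^{\lambda\cdot q}\,b_p^{\lambda\cdot w}\;y\;\bigl(\alpha_{p,\lambda,j}\,c_p^{w_j}\bigr)^{-1}.\tag{2}$$
Since $\mathrm{PGL}_p$ has trivial centre, $G$ acts faithfully. Let $Y^\circ\subset Y$ be the dense open set where $G$ acts freely. It is stable under $Q$.

Let $S$ be a $k$-scheme and let $d=(d_1,d_2)$ be a pair of units on $S$. Adjoining sixth roots of $d_1$ and $d_2$ gives a $Q$-torsor $\widetilde S\to S$. The group $Q\times G$ acts freely on $Y^\circ\times\widetilde S$, with $G$ acting trivially on $\widetilde S$. For a subgroup $H\subset Q\times G$, put
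$$X_d=(Y^\circ\times\widetilde S)/(Q\times G),\qquad X_d^H=(Y^\circ\times\widetilde S)/H.$$
These constructions commute with base change on $S$. The morphism $X_d\to S$ is smooth, with geometric fibres $Y^\circ/G$.

A point $z$ of $X_d$ with values in a field or semilocal ring $O$ determines a $(Q\times G)$-torsor over $O$. The induced $W$-torsor has a Kummer class, which we denote by
$$f(z)=(f_1,f_2)\in(O^*/O^{*6})^2.$$

### Two families of points

For $\varepsilon\in\{0,1\}$, let $Q_\varepsilon=\{(q,\varepsilon q)\}\subset Q\times W$, and let $\pi_\varepsilon:X_d^{Q_\varepsilon}\to X_d$ be the corresponding finite étale cover.

**Lemma 2.1.**

(a) *$X_d^{Q_\varepsilon}$ is a fibrewise dense open subset of a product of projectivized vector bundles over $S$.*

(b) *For every point $y$ of $X_d^{Q_\varepsilon}$, we have $f(\pi_\varepsilon(y))=(d_1^\varepsilon,d_2^\varepsilon)$.*

(c) *Suppose $S=\operatorname{Spec}F$ and $d_1,d_2$ are sixth powers in the field $F$. Then $\pi_0$ and $\pi_1$ are isomorphic covers of $X_d$, with source $Y^\circ_F$.*

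*Proof.* The elements $a_pb_p^\varepsilon$ and $c_p$ of $\mathrm{PGL}_p(k)$ lift to matrices of order dividing $6$; for $a_2b_2$, multiply by $i$. So the action of $Q_\varepsilon$ on each factor $\mathrm{PGL}_p\subset\mathbb P(M_p)$ comes from a linear action on the matrix space $M_p$. Descent gives (a).

The $Q_\varepsilon$-torsor $Y^\circ\times\widetilde S\to X_d^{Q_\varepsilon}$ is the pullback of $\widetilde S\to S$. This gives (b).

For (c), choose $e\in\widetilde S(F)$. Both covers are then identified with the map $Y_F^\circ\to X_d$, $y\mapsto[y,e]$. ∎

### Two rational covers

**Lemma 2.2.** *Let $p\in\{2,3\}$, and let $F\supset k$ be a field. The twist of $\mathrm{PGL}_p/A_p$ by any $\mathrm{PGL}_p$-torsor over $F$ is $F$-rational.*

*Proof.* Consider pairs $([\alpha],[\beta])$ of invertible matrices up to scalars with $\alpha\beta=\zeta_p\beta\alpha$. The matrix $\beta$ permutes the eigenspaces of $\alpha$ cyclically, so every such pair is geometrically conjugate to $([a_p],[b_p])$. The stabilizer of this pair is $A_p$. The twist is therefore the variety of such pairs in a central simple $F$-algebra $D$ of degree $p$.

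Project to $[\alpha]$. The image consists of the invertible classes whose reduced characteristic polynomial has the form $T^p-c$. The condition on $\beta$ is linear, so the projection is an open subset of a projectivized vector bundle over this image.

If $p=2$, the image is open in the plane $\operatorname{Trd}\alpha=0$. If $p=3$, it is open in the smooth six-dimensional quadric
$$\operatorname{Trd}\alpha=\operatorname{Trd}\alpha^2=0.$$
This quadric has a point over a splitting field of $D$ of odd degree. By Springer's theorem it has an $F$-point, so it is rational. ∎

The last step is a familiar argument for Wedderburn's theorem on algebras of degree three.

Let $W_p$ be the $p$-primary part of $W$. It centralizes $A_p^I$, and $G_p=A_p^I\times W_p$ is a Sylow $p$-subgroup of $G$.

**Proposition 2.3.** *If $S=\operatorname{Spec}K$ for a field $K$, then $X_d^{Q\times G_p}$ is $K$-rational for $p=2,3$. Hence $X_d$ has unirational parametrizations of degrees $3^{14}$ and $2^{14}$.*

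*Proof.* On $Y^{(p')}$, the group $Q$ acts by left translations, through a homomorphism that lifts to $(\mathrm{GL}_{p'})^I$. By Hilbert's Theorem 90, $(Y^{(p')}\times\widetilde S)/Q$ is isomorphic to $Y_K^{(p')}$, compatibly with right translations.

The group $G_p$ acts on $Y^{(p')}$ through $W_p$, which acts freely by right multiplication by powers of $c_{p'}$. After diagonalizing $c_{p'}$, this action is by translations on a dense open split torus, given by the matrices with all entries nonzero. The quotient of that torus is again a split torus. Thus
$$Y'=(Y^{(p')}\times\widetilde S)/(Q\times W_p)$$
is $K$-rational.

On $Y^{(p)}/A_p^I=(\mathrm{PGL}_p/A_p)^I$, the group $Q\times W_p$ acts by left translations. So the generic fibre of $X_d^{Q\times G_p}\to Y'$ is open in a product of twists as in Lemma 2.2, and is rational. ∎

## 3. Two lemmas on valuations

Call a valued field $(F,\nu)$ containing $k$ *admissible* if its residue field is algebraically closed of characteristic different from $2$ and $3$. The valuation need not be trivial on $k$.

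Let $\Gamma$ be the value group. For $g=(g_1,g_2)\in(F^*)^2$, let $\operatorname{rk}_p(g)$ be the dimension of the span of $\nu(g_1),\nu(g_2)$ in $\Gamma/p\Gamma$. Call $g$ *full* if
$$\operatorname{rk}_2(g)=\operatorname{rk}_3(g)=2.$$
These notions depend only on $g$ modulo sixth powers. We write $g^\lambda=g_1^{\lambda_1}g_2^{\lambda_2}$.

**Lemma 3.1.** *Let $(F,\nu)$ be admissible, let $d\in(F^*)^2$ be full, and let $z\in X_d(F)$. Put $f=f(z)$. If $\operatorname{rk}_2(f)\ge1$ and $\operatorname{rk}_3(f)\ge1$, then $f$ is full.*

*Proof.* We may replace $F$ by its henselization. Every Galois extension of $F$ of degree $2^a3^b$ is then totally and tamely ramified, hence abelian [EP, §5.3].

Lifting $z$ to $Y^\circ\times\widetilde S$ gives a homomorphism $\varphi:\operatorname{Gal}_F\to Q\times G$ with abelian image, and a point $y\in Y(F^{\rm sep})$ with $\sigma(y)=\varphi(\sigma)^{-1}y$. Write $\varphi(\sigma)=(q(\sigma),\alpha(\sigma)w(\sigma))$. For each $(p,\lambda,j)$, formula (2) shows that the two cocycles
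$$\varphi_L(\sigma)=a_p^{\lambda\cdot q(\sigma)}b_p^{\lambda\cdot w(\sigma)},\qquad \varphi_R(\sigma)=\alpha_{p,\lambda,j}(\sigma)\,c_p^{w_j(\sigma)}$$
are cohomologous in $\mathrm{PGL}_p$. The Brauer class of $\varphi_L$ is, up to sign, the degree-$p$ symbol $(d^\lambda,f^\lambda)_p$.

Fix $p$. Since $\operatorname{rk}_{p'}(f)\ge1$, we can choose $j$ such that $f_j$ is not a $p'$-th power. For this $j$ and every $\lambda$, the image of $\varphi_R$ is abelian and not contained in $A_p$. By $(*)$, it has order $p'$. The symbol is therefore split by an extension of degree $p'$. As it is also $p$-torsion,
$$(d^\lambda,f^\lambda)_p=0\qquad\text{for all three }\lambda.$$

Thus $f^\lambda$ is a norm from $F(\sqrt[p]{d^\lambda})$. Since $d$ is full, this extension is totally ramified of degree $p$, and its norms have valuation in $p\Gamma+\mathbb Z\nu(d^\lambda)$. So $\nu(f^\lambda)$ is a multiple of $\nu(d^\lambda)$ in $\Gamma/p\Gamma$.

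Taking $\lambda=(1,0)$ and $(0,1)$ gives $\nu(f_i)=m_i\nu(d_i)$ in $\Gamma/p\Gamma$, with $m_i\in\mathbb F_p$. Taking $\lambda=(1,1)$ gives $m_1=m_2$. This common value is nonzero because $\operatorname{rk}_p(f)\geq1$. Hence $\operatorname{rk}_p(f)=2$. ∎

Now let $(F,\nu)$ be admissible with value group $\Delta\times\Gamma_0$, ordered lexicographically. Here $\Delta$ is any ordered abelian group, possibly zero. For $\tau\in\mathbb R$, define a valuation on $F(s)$ by
$$\nu_\tau\Bigl(\sum c_ns^n\Bigr)=\min_n\bigl(\nu(c_n)+(0,n\tau)\bigr)\in\Delta\times\mathbb R.$$
Call $\tau$ *generic* if $\tau\notin\mathbb Q(\sqrt2)$. In that case the minimum is attained only once. The residue field is then unchanged, so $\nu_\tau$ is admissible, with value group $\Delta\times(\Gamma_0\oplus\mathbb Z\tau)$.

**Lemma 3.2.** *Suppose $d\in(F(s)^*)^2$ is full for $\nu_\tau$ for every generic $\tau$, and let $z\in X_d(F(s))$. Then $f(z)$ is full either for all generic $\tau$ or for none.*

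*Proof.* Choose representatives $f_1,f_2$ of $f(z)$. The first coordinate of $\nu_\tau(f_i)$ is independent of $\tau$. The second is a continuous piecewise affine function of $\tau$ with finitely many break points. Between consecutive break points,
$$\nu_\tau(f_i)=(\delta_i,\gamma_i+n_i\tau)$$
for fixed vectors $e_i=(\delta_i,\gamma_i,n_i)\in\Delta\oplus\Gamma_0\oplus\mathbb Z$. For generic $\tau$ in such an interval, $\operatorname{rk}_p(f)$ is the rank of $e_1,e_2$ modulo $p$.

By continuity, at a break point $\tau_0$ both vectors change by elements of
$$\{(0,\gamma,n):\gamma+n\tau_0=0\}.$$
This group is cyclic, since the coordinate $n$ embeds it in $\mathbb Z$. Hence each $\operatorname{rk}_p(f)$ changes by at most one. If $f$ is full on one side of $\tau_0$, both ranks are at least one on the other side. By Lemma 3.1, $f$ is full there too. ∎

## 4. Proof of Theorem B

Choose $d_1,d_2\in K^*$ with valuations $1$ and $\sqrt2$. Choose a valued extension $(F,\nu)$ of $K$ with the same value group and algebraically closed residue field, and take it henselian, so that $\zeta_{12}\in F$. Assume first that $\zeta_{12}\in K$.

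**The variety $X_d$ is not retract rational over $F$.** Suppose we have data (1) over $F$. By Lemma 2.1(a) and (b), there are points $z_0,z_1\in U(F)$ with $f(z_0)=(1,1)$ and $f(z_1)=d$. Let $O$ be the semilocal ring of $\mathbb P^1_F$ at $0$ and $\infty$, and put
$$z(s)=\rho\left(\frac{\iota(z_1)+s\,\iota(z_0)}{1+s}\right)\in U(O).$$
Represent $f(z(s))$ by units $f_1,f_2$ of $O$. For $\tau\gg0$ we have $\nu_\tau(f_i)=\nu(f_i(0))$, so the pair is full. For $\tau\ll0$ we have $\nu_\tau(f_i)=\nu(f_i(\infty))\in6\Gamma_0$, so it is not full. This contradicts Lemma 3.2 with $\Delta=0$.

**The group scheme.** By Lemma 2.1(a), $X_d^{Q_0}$ is open in $\prod_{i=1}^{12}\mathbb P(V_i)$, where the $V_i$ are $K$-vector spaces of dimension $4$ or $9$. Since $G$ commutes with $Q$, its action gives an embedding $G\subset\prod\mathrm{PGL}(V_i)$.

Let $\mathcal G$ be the preimage of $G$ in $\prod\mathrm{SL}(V_i)$. It is a central extension of $G$ by $\mu=\mu_4^6\times\mu_9^6$. So it is finite, étale and solvable, and it acts faithfully on $V=\bigoplus V_i$.

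Let $H\subset G$ be a subgroup, with preimage $\mathcal H\subset\mathcal G$. A dense open subset of $V/\mathcal H$ is a torsor over $X_d^{Q\times H}$ under the split torus $\mathbb G_m^{12}/\mu$. Hence $V/\mathcal H$ is birational to $X_d^{Q\times H}\times\mathbb A^{12}$.

Taking $H=G_2$ and $H=G_3$, Proposition 2.3 shows that $V/\mathcal G$ has unirational parametrizations of coprime degrees. Taking $H=G$, remark (E1) shows that $V/\mathcal G$ is not retract rational, even over $F$.

If $\zeta_{12}\notin K$, carry out the construction over $K'=K(\zeta_{12})\subset F$. The group $R_{K'/K}\mathcal G$ acts faithfully on the $K$-vector space $R_{K'/K}V$, with quotient $R_{K'/K}(V/\mathcal G)$. Now apply (E2). ∎

## 5. Proof of Theorem A

In characteristic zero, put $k_0=\mathbb Q(\zeta_{12})$ and $t=5$. In characteristic $\ell\ge5$, put $k_0=\mathbb F_\ell(\zeta_{12})(t)$. On $\mathbb A^3_{k_0}$ define
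$$h=(x_3^2+x_1^3-x_2^3)^2-4x_3^2(x_1^3+1),\qquad d_i=\frac{x_ih+t}{h+t}\quad(i=1,2).$$
Let $S$ be the open set where $(h+t)(x_1h+t)(x_2h+t)\ne0$, and let $X$ be the total space of $X_d\to S$.

This is a smooth quasi-projective $k_0$-variety of dimension $69$. Proposition 2.3, applied over the rational function field $k_0(S)$, gives unirational parametrizations of $X$ of degrees $2^{14}$ and $3^{14}$.

**It suffices to show that $X$ is not retract rational over $\bar k_0$.** Indeed, data (1) over an extension of $\bar k_0$ can be spread out and specialized to $\bar k_0$. Fields without $\zeta_{12}$ are then handled by (E2). So suppose that we have data (1) for $X$ over $\bar k_0$.

We will construct two rational curves in $U$ with the same endpoints. The retraction deforms one into the other, and this will contradict Lemma 3.2.

### Step 1. A valued field

Let $v:\bar k_0^*\to\mathbb Q$ extend the $t$-adic valuation, with $v(t)=1$. Its residue field $\kappa$ is algebraically closed of characteristic at least $5$. Fix compatible powers $t^\gamma\in\bar k_0$ for $\gamma\in\mathbb Q$.

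Let $C$ be the elliptic curve $\eta^2=\xi^3+1$. The locus $\{h=0,\ x_3\ne0\}$ is isomorphic to an open subset of $C\times C$, via
$$\xi_1=x_1,\qquad \xi_2=x_2,\qquad\eta_1=\frac{x_3^2+x_1^3-x_2^3}{2x_3},\qquad\eta_2=x_3-\eta_1.$$
On this locus, $\partial h/\partial x_3=8x_3\eta_1\eta_2$. Put $F_0=\kappa(C\times C)$. Since every map from $\mathbb P^1$ to an elliptic curve is constant, we have the following rigidity property.

**(R)** *Every solution of $h=0$, $x_3\ne0$ in $F_0(s)^3$ lies in $F_0^3$.*

The good reduction of $C\times C$ extends $v$ to $\bar k_0(C\times C)$. Let $F$ be the completion. Its value group is $\mathbb Q$ and its residue field is $F_0$. The point $b=(\xi_1,\xi_2,\eta_1+\eta_2)\in F^3$ satisfies $h(b)=0$. Its reduction $\bar b$ has nonzero coordinates, and $\nabla h(\bar b)\ne0$.

The functions $\bar b_1,\bar b_2$ are local parameters at the point $((0,1),(0,1))$ of $C\times C$ over $\kappa$. Let $u$ be the monomial valuation of $F_0$ at this point with
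$$u(\bar b_1)=1,\qquad u(\bar b_2)=\sqrt2.$$
It has value group $\Gamma_0$ and residue field $\kappa$. For $c\in F^*$, let $u(c)$ denote the value of $u$ on the residue of $c/t^{v(c)}$. The composite valuation
$$\nu=(v,u):F^*\to\mathbb Q\times\Gamma_0$$
is admissible. From now on we work over $F$.

### Step 2. Two rational curves

Choose $m\in(\kappa^*)^3$ with $h(m)\ne0$ and $\nabla h(\bar b)\cdot(m-\bar b)\ne0$. The image of $U$ in $S$ is Zariski open, and nonempty $v$-adically open subsets of $F^3$ are Zariski dense. So this image contains $F$-points $P,P'$ with integral coordinates such that
$$P\text{ reduces to }\bar b,\qquad 1<v(h(P))<\infty,\qquad P'\text{ reduces to }m.$$

The residues of $d_i(P)$ and $d_i(P')$ are $1$ and $m_i$. By Hensel's lemma, all four elements are sixth powers in $F$. By Lemma 2.1(c) and the density of $Y^\circ(F)$, there are points $z,z'\in U(F)$ above $P,P'$ that lift to $F$-points of both covers $\pi_0$ and $\pi_1$.

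Let $O$ be the semilocal ring of $\mathbb P^1_F$ at $0$ and $\infty$, and consider the line
$$P(s)=\frac{P+sP'}{1+s}\in S(O).$$
Vector bundles over $O$ are free. By Lemma 2.1(a) and the Chinese remainder theorem, the line lifts to each cover with prescribed values at $0$ and $\infty$. We obtain $z_0(s),z_1(s)\in U(O)$ above $P(s)$ with
$$z_\varepsilon(0)=z,\qquad z_\varepsilon(\infty)=z',\qquad f(z_0(s))=(1,1),\qquad f(z_1(s))=d(P(s)).\tag{3}$$

For $r\in\mathbb R$, let $v_r$ be the Gauss extension of $v$ to $F(s)$ with $v_r(s)=r$. The polynomial $(1+s)^6h(P(s))$ has integral coefficients, degree $6$, and constant term $h(P)$. By the choice of $m$, its coefficients of $s$ and $s^6$ are units. Therefore
$$v_r\bigl(h(P(s))\bigr)=\max\bigl(0,\ \min(r,\,v(h(P)))\bigr).\tag{4}$$

### Step 3. A square of valuations

Let $O'$ be the semilocal ring of $\mathbb P^1_F\times\mathbb P^1_F$ at the four points $\{0,\infty\}^2$. Put
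$$\Phi(s_1,s_2)=\rho\left(\frac{\iota(z_1(s_1))+s_2\,\iota(z_0(s_1))}{1+s_2}\right)\in U(O').$$
Its restrictions to $s_2=0$ and $s_2=\infty$ are $z_1$ and $z_0$. Its restrictions to $s_1=0$ and $s_1=\infty$ are the constants $z$ and $z'$.

Write $x_i,h,d_i$ also for their pullbacks by $\Phi$. Represent $f(\Phi)$ by units $f_1,f_2$ of $O'$. The six functions
$$x_1,\ x_2,\ x_3,\ h,\ f_1,\ f_2$$
are all units of $O'$. So each is a quotient of two polynomials in $s_1,s_2$ of the same bidegree, in both of which all four corner monomials occur. Fix these twelve polynomials.

For $r\in\mathbb R^2$, define $v_r(\sum c_ns^n)=\min_n(v(c_n)+n\cdot r)$. Call the terms attaining the minimum *dominant*.

Choose a rational number $R>1$ larger than the difference between the valuations of any two nonzero coefficients of the twelve polynomials. Because the corner monomials occur, dominant terms have $s_j$-exponent zero when $r_j=R$, and maximal $s_j$-exponent when $r_j=-R$. So on the top, bottom, right and left sides of the square $D=[-R,R]^2$, dominant terms are computed from the restrictions $z_1$, $z_0$, $z$ and $z'$, respectively.

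Cut $D$ along all lines on which two distinct terms of one of the twelve polynomials have equal value. This divides $D$ into convex polygons with rational vertices, called *cells*. In the interior of a cell $\sigma$, each polynomial has a unique dominant term. Taking quotients, each of the six functions $g$ has a *leading monomial*
$$g_\sigma=cs^n,\qquad c\in F^*,\quad n\in\mathbb Z^2.$$
We have $v_r(g)=v(c)+n\cdot r$ on all of $\sigma$.

Call $\sigma$ *marked* if the following two conditions hold.

- **(M1)** For $i=1,2,3$, the monomial $(x_i)_\sigma$ is a constant of valuation zero with residue $\bar b_i$.
- **(M2)** Writing $(f_i)_\sigma=c_is^{n_i}$, the two vectors $(u(c_i),n_i)\in\Gamma_0\oplus\mathbb Z^2$ are linearly independent modulo $2$ and modulo $3$.

Fix an irrational number $\theta\in(0,1)$, and consider the level set
$$\Sigma=\{r\in D:\ v_r(h)=\theta\}.$$
It contains no rational point, and in particular no vertex. Hence it meets each cell either in the empty set or in a segment joining interior points of two different edges.

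On the right side of $D$ we have $v_r(h)=v(h(P))>1$, and on the left side $v_r(h)=0$. Together with (4), this gives
$$\Sigma\cap\partial D=\{(\theta,R),(\theta,-R)\}.$$
Thus $\Sigma$ is a finite graph in which these two points have valence one and all other vertices have valence two. **It therefore contains a path from $(\theta,R)$ to $(\theta,-R)$.**

At both endpoints the dominant terms are unique, since $\theta$ is irrational. So the leading monomials on the first and last cells of the path are the $v_\theta$-leading monomials along $z_1$ and $z_0$. Such leading monomials are well defined and multiplicative up to constants with residue $1$, and these constants do not affect (M1) or (M2).

Along $P(s)$, the function $x_i$ has $v_\theta$-leading monomial $x_i(P)$. We also have
$$\frac{d_i}{x_i}=\frac{1+t/(x_ih)}{1+t/h}.\tag{5}$$
Since $v_\theta(h)=\theta<1=v(t)$, the function $d_i$ has the same leading monomial as $x_i$.

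By (3), the vectors in (M2) are therefore congruent modulo $6$ to $(1,0)$ and $(\sqrt2,0)$ on the first cell, and to zero on the last cell. **The first cell is marked, and the last cell is not.**

### Step 4. Marks propagate along $\Sigma$

Let $\sigma$ be marked, and let $\sigma'$ share with it an edge containing a point $r\in\Sigma$. We show that $\sigma'$ is marked.

A change of variables $s_j\mapsto t^{\gamma_j}s^{n^{(j)}}$, with $\gamma_j\in\mathbb Q$ and $n^{(1)},n^{(2)}$ a basis of $\mathbb Z^2$, takes monomials to monomials. It preserves (M1) and (M2), because $u(t^\gamma)=0$. So we may assume that the edge lies on the line $r_2=0$, with $\sigma$ on the side $r_2\geq 0$. Then $r=(r_1,0)$, and $r_1$ is irrational.

In each of our (now Laurent) polynomials, all $v_r$-dominant terms have the same $s_1$-exponent. Among these terms, the one with least $s_2$-exponent is dominant on $\sigma$. The one with greatest $s_2$-exponent is dominant on $\sigma'$.

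*Condition (M1).* The residue field of $v_r$ is $F_0(s_2)$. By (M1) for $\sigma$, each $x_i$ is a $v_r$-unit. The leading terms of its residue $\bar x_i$ at $s_2=0$ and $s_2=\infty$ are the reductions of $(x_i)_\sigma$ and $(x_i)_{\sigma'}$.

Since $v_r(h)=\theta>0$, we have $h(\bar x)=0$. By (R), $\bar x$ is constant, so $\bar x=\bar x(0)=\bar b$. Hence (M1) holds for $\sigma'$.

*Condition (M2).* Give $F'=F(s_1)$ the Gauss extension of $\nu$ with $\nu(s_1)=(r_1,0)$. It is admissible, with value group $\Delta\times\Gamma_0$ for $\Delta=\mathbb Q\oplus\mathbb Zr_1$. Consider the valuations $\nu_\tau$ of §3 on $F'(s_2)$. Their first coordinate is $v_r$, and
$$\nu_\tau(cs_1^{n}s_2^{n'})=\bigl(v(c)+nr_1,\ u(c)+n'\tau\bigr).\tag{6}$$

By (5) and $\theta<1$, each $d_i$ is a $v_r$-unit with residue $\bar b_i$. Therefore $\nu_\tau(d_1)=(0,1)$ and $\nu_\tau(d_2)=(0,\sqrt2)$. In particular, $d$ is full for every generic $\tau$.

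For $\tau\gg0$ we have $\nu_\tau(f_i)=\nu_\tau((f_i)_\sigma)$. For $\tau\ll0$ we have $\nu_\tau(f_i)=\nu_\tau((f_i)_{\sigma'})$. By (6) and the divisibility of $\mathbb Q$, fullness of $(f_1,f_2)$ for generic $\tau$ in these two ranges is exactly (M2) for $\sigma$ and for $\sigma'$. Lemma 3.2, applied to $\Phi\in X_d(F'(s_2))$, shows that (M2) holds for $\sigma'$.

So every cell along the path of Step 3 is marked, including the last one. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem C

This section is independent of §§2–5. We use the following known results in characteristic zero.

**(T1)** A torus split by a cyclic extension is retract rational ([EM], [CTS, Proposition 2], [Sal, Theorem 3.14]).

**(T2)** For smooth projective varieties, the geometric Picard group, as a Galois module up to permutation summands, is a stable birational invariant. A torus is stably rational if and only if this module is stably permutation for a smooth projective model. This condition depends only on the character lattice of the torus [Vos, §4].

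**(T3)** There is a lattice $M$ for the cyclic group of order $46$ such that, for every cyclic field extension of degree $46$, the associated torus is not stably rational. One may take the lattice from Noether's problem for $\mathbb Z/47$ over $\mathbb Q$ ([Swa], [Vos]).

**(NS)** Let $\mathcal X$ be a regular flat projective scheme over $\mathbb C[[t]]$. Suppose its special fibre is a reduced simple normal crossing divisor $D_1\cup D_2$, with $D_1$, $D_2$ and $D_1\cap D_2$ irreducible. If the geometric generic fibre is stably rational, then
$$[D_1]+[D_2]-[D_1\cap D_2]=[\mathrm{pt}]$$
in the free abelian group on stable birational classes of complex varieties [NS].

**Construction.** Let $T=\operatorname{Spec}\mathbb C[M]$, with its action of $\mu_{46}$. The morphism
$$(T\times\mathbb G_m)/\mu_{46}\longrightarrow\mathbb G_m/\mu_{46}=\mathbb G_m$$
is a family of tori. Compactify it to a morphism $\psi=[\psi_1:\psi_2]:Z\to\mathbb P^1$, with $Z$ smooth and projective. The variety $Z$ is unirational.

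Let $B=\{g=0\}\subset\mathbb P^2$ be a smooth cubic curve. Let $\mathcal S$ be the blow-up of $\mathbb P^2_{\mathbb C[[t]]}$ along $g=t=0$. Its special fibre is $\mathbb P^2\cup E$, where $E$ is ruled over $B$ and $\mathbb P^2\cap E\cong B$.

The line bundle $\mathcal O(4)(-E)$ is generated by the sections $gl+tq$, where $l$ is a complex linear form and $q$ is a complex quartic form. Take two general such sections $\sigma_i=gl_i+tq_i$, and put
$$\mathcal X=\{\sigma_1\psi_2=\sigma_2\psi_1\}\subset\mathcal S\times Z.$$
This is a general member of a base-point-free linear system. By Bertini's theorem, it cuts out a smooth divisor $X_D$ on $D\times Z$ for each $D\in\{\mathbb P^2,E,B\}$. Hence $\mathcal X$ is regular and flat. Its special fibre is the reduced simple normal crossing divisor $X_{\mathbb P^2}\cup X_E$, with double locus $X_B$.

On each $D$, the pencil $\phi=\sigma_1/\sigma_2$ is nonconstant, with base locus of codimension at least two. Away from that locus, $X_D\to D$ is the pullback of the flat morphism $\psi$, whose generic fibre is geometrically integral. So $X_D$ is irreducible, and its birational type is as follows.

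- On $\mathbb P^2$ we have $\phi=l_1/l_2$. So $X_{\mathbb P^2}$ is birational to $Z\times\mathbb P^1$.
- On $E$ we have $\phi=(sl_1+q_1)/(sl_2+q_2)$, where $s=g/t$ is a fibre coordinate. Thus $\mathbb C(E)=\mathbb C(B)(\phi)$, and $X_E$ is birational to $B\times Z$.
- On $B$, the function $\phi=l_1/l_2$ has a simple zero. So $\phi^{1/46}$ generates an extension of $K=\mathbb C(B)$ of degree $46$. The generic fibre of $X_B\to B$ is a smooth projective model of a $K$-torus $T_B$, which is not stably rational by (T3).

Let $\mathbb K$ be an algebraic closure of $\mathbb C((t))$. The smooth projective variety $\mathcal X_{\mathbb K}$ is likewise birational to a torus over $\mathbb K(\mathbb P^2)$ split by a cyclic extension.

**It is retract rational.** By (T1), this torus is retract rational over $\mathbb K(\mathbb P^2)$. Spreading out the retraction over an open subset of $\mathbb P^2_{\mathbb K}$ shows that $\mathcal X_{\mathbb K}$ is retract rational over $\mathbb K$.

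**It is not stably rational.** Otherwise (NS) gives
$$[Z]+[B\times Z]=[\mathrm{pt}]+[X_B].$$
Since $B\times Z$ is not stably rational, it must be stably birational to $X_B$.

Both varieties have unirational general fibres over the elliptic curve $B$. So a stable birational equivalence between them induces an automorphism of $B$. After composing with an automorphism of $B\times Z$, we may assume that it induces the identity. Then $T_B$ is stably $K$-birational to $Z_K$.

As $Z$ is a smooth projective unirational complex variety, $\operatorname{Pic}(Z_{\bar K})=\operatorname{Pic}(Z)$ is free of finite rank, with trivial Galois action. By (T2), $T_B$ is stably rational, a contradiction.

Finally, $\mathbb K$ is isomorphic to $\mathbb C$ as an abstract field. Transporting $\mathcal X_{\mathbb K}$ along such an isomorphism proves Theorem C. ∎
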